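\documentclass[a4paper, 12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{On amenability and the topological dynamics of gauge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Fact}[Theorem]{Fact}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Gau}{Gau}
\DeclareMathOperator{\spn}{span}

\begin{document}

\maketitle

\begin{abstract}
For $X$ a compact space and $K$ a compact Lie group, we prove that the group $C(X,K)$ is amenable in the uniform topology. This solves the problem of Carey and Grundling for continuous gauge groups, in all dimensions. The same holds for the continuous gauge group of any principal bundle over $X$ with amenable Lie structure group. We deduce that the unitary group of every unital type I or approximately subhomogeneous $C^*$-algebra is amenable in the norm topology. In the abelian case we exhibit a monothetic quotient of $c_0$ on which all weakly almost periodic functions are constant, answering a question of Megrelishvili.
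\end{abstract}

\section{Introduction and preliminaries}

A topological group $G$ is \emph{amenable} if every continuous action of $G$ on a nonempty compact space preserves a regular Borel probability measure. It is enough to find such a measure on one particular flow, the \emph{universal ambit} of $G$. Given a compact space $X$ and a compact Lie group $K$, the continuous maps from $X$ to $K$ form a topological group $C(X,K)$ under pointwise multiplication and uniform convergence. It is the \emph{gauge group} of the trivial $K$-bundle over $X$. Motivated by the existence of gauge invariant states, Carey and Grundling \cite{CG} raised the problem of whether $C(X,\U(n))$, $C(X,\SU(n))$ and their smooth analogues are amenable when $X$ is a compact manifold. See also \cite{Pestov-questions}, \cite{Pestov-loops}.

\medskip

For nonabelian $K$, the earlier results on the uniform topology that we know of concern one-dimensional $X$. Malliavin and Malliavin \cite{MM} used Wiener measure to treat the interval and the circle. Pestov \cite{Pestov-loops} proved a variant of amenability for paths and loops of finite energy. In higher dimensions, \cite{CG} gives amenability for a coarser topology. Alekseev, Schmidt and Thom \cite{AST} applied the one-dimensional case to unitary groups. They proved that the unitary group of a stably finite classifiable $C^*$-algebra is amenable in the norm topology, provided that $K_0$ is torsion-free.

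\medskip

Here we prove that $C(X,K)$ is always amenable. In fact we allow arbitrary principal bundles over compact spaces and arbitrary amenable Lie structure groups (Theorem \ref{thm:gauge}). The application to unitary groups (Theorem \ref{thm:unitary}) removes, in particular, the assumption on $K_0$. We do not settle the problem for smooth maps with the $C^\infty$ topology.

\medskip

Our argument can be phrased using the description by Gismatullin, Penazzi and Pillay \cite{GPP} of the universal ambit as a quotient of a saturated extension $G^*$, in which infinitesimally close elements are identified. In these terms, we look for a random element of $G^*$ whose law is preserved by $G$ \emph{up to infinitesimal displacements}. For a group of paths there is a natural candidate. Cut the interval into infinitesimal pieces, choose independent values at the division points, and interpolate. A standard path is constant on each piece up to an infinitesimal error, and in the uniform metric the errors on different pieces do not add up. What is needed is a rule of interpolation that depends uniformly on the endpoints. Such a rule exists in $K$ if it is allowed to be random. Moreover it passes from $K$ to $C([0,1]^k,K)$, so that we can induct on the dimension. We carry out the estimates with finite subdivisions and pass to the ambit at the end.

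\medskip

For abelian groups amenability is automatic, but the same use of independent choices in a uniform metric has another consequence. Megrelishvili \cite{Meg-homeo} showed that the group of increasing homeomorphisms of $[0,1]$ has no nonconstant weakly almost periodic function. He asked whether a nontrivial abelian group can have this property; see \cite{Meg-problems}, \cite{GM}. Ferri and Galindo \cite{FG} proved that these functions do not determine the topology of $c_0$. In Theorem \ref{thm:abelian} we show that on a quotient of $c_0$ by a discrete subgroup they are all constant, as are all uniformly continuous tame functions.

\medskip

The rest of this introduction collects the background that we use. Topological spaces are Hausdorff, $I=[0,1]$, and spaces of maps into a metric space carry the supremum metric. For the following see \cite{Rickert} and \cite{GH}.

\begin{Fact}\label{fact:perm}
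\begin{enumerate}
\item[(i)] A topological group is amenable if and only if there is a left invariant mean on its bounded right uniformly continuous functions.
\item[(ii)] Compact groups and solvable groups are amenable. So are open subgroups and continuous homomorphic images of amenable groups.
\item[(iii)] If $\varphi\colon G\to H$ is a continuous open homomorphism, not necessarily onto, and $H$ and $\ker\varphi$ are amenable, then $G$ is amenable.
\item[(iv)] If every finite subset of some dense subset of $G$ lies in an amenable subgroup, then $G$ is amenable.
\item[(v)] The quotient of a connected amenable Lie group by its solvable radical is compact.
\end{enumerate}
\end{Fact}

Let $M$ be the structure consisting of a topological group $G$ with a predicate for each of its subsets. The type space $S_G(M)$ is then the space of ultrafilters on $G$, and the continuous functions on it are the extensions of the bounded functions on $G$. Let $G^*$ be the corresponding group in a sufficiently saturated elementary extension. Call $g\in G^*$ \emph{infinitesimal} if $g\in V^*$ for every neighbourhood $V$ of $1$.

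\begin{Fact}[{\cite[Proposition 2.2]{GPP}}]\label{fact:ambit}
Among the bounded equivalence relations on $G^*$ that are type-definable over $M$ and relate $g$ to $h$ whenever $gh^{-1}$ is infinitesimal, let $E$ be the finest. Then $G^*/E$, with the logic topology, is the universal ambit of $G$.
\end{Fact}

Thus restriction to $G$ identifies $C(G^*/E)$ with the algebra of bounded right uniformly continuous functions on $G$.

By a \emph{metric group} we will mean a Polish group with a compatible \emph{bi-invariant} metric $d\le 1$. We often use the inequality $d(ab,a'b')\le d(a,a')+d(b,b')$ and the equality $d(a^{-1},b^{-1})=d(a,b)$. If $H$ is a metric group then so is $C(I^k,H)$.

For Borel probability measures $\mu,\mu'$ on a metric group, put
\[
D(\mu,\mu')=\sup\Big\{\Big|\int f\,d\mu-\int f\,d\mu'\Big| : f \text{ is real-valued and $1$-Lipschitz}\Big\}.
\]
By Kantorovich--Rubinstein duality, $D(\mu,\mu')$ is the least expected value of $d(a,a')$ over all \emph{couplings}, that is, random pairs $(a,a')$ with marginal laws $\mu$ and $\mu'$. We write $h\mu$ for the left translate of $\mu$ by $h$.

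\begin{Definition}
A metric group $G$ \emph{has almost invariant measures} if for every finite $F\subseteq G$ and every $\eps>0$ there is a Borel probability measure $\mu$ on $G$ with $D(h\mu,\mu)<\eps$ for all $h\in F$.
\end{Definition}

The next lemma is the easy direction of a characterization of amenability due to Schneider and Thom \cite{ST}.

\begin{Lemma}\label{lem:criterion}
A metric group with almost invariant measures is amenable.
\end{Lemma}
\begin{proof}
Choose a measure $\mu_{F,\eps}$ for each pair $(F,\eps)$, and view it as a state on $C(G^*/E)$. Let $m$ be a weak$^*$ cluster point as $F$ increases and $\eps\to 0$. Then $m$ is left invariant on Lipschitz functions. These are uniformly dense in the bounded uniformly continuous functions, so $m$ is an invariant probability measure on $G^*/E$.
\end{proof}

\section{The case of cubes}

In this section $K$ is a compact connected Lie group, with a bi-invariant Riemannian metric of diameter at most $1$. We show that $C(I^k,K)$ is amenable for every $k$. We first say what kind of interpolation is needed.

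\begin{Definition}\label{def:comb}
Let $H$ be a metric group and $C\ge 1$. We say that $H$ is \emph{randomly $C$-combable} if for every $\eta>0$ there is a Borel family $(\nu_b)_{b\in H}$ of probability measures on $C(I,H)$ such that:
\begin{enumerate}
\item[(i)] $\nu_b$ is concentrated on paths from $1$ to $b$;
\item[(ii)] for all $b,b'\in H$ there is a coupling $(\gamma,\gamma')$ of $\nu_b$ and $\nu_{b'}$ such that
\[
d(\gamma,\gamma')\le C\,d(b,b')+\eta
\]
with probability at least $1-\eta$.
\end{enumerate}
\end{Definition}

It is essential that $C$ does not depend on $\eta$. Unless $K$ is trivial, one cannot choose a single path from $1$ to $b$ continuously in $b\in K$, so some randomness is necessary. The following lemma is an elementary substitute for the Brownian motion used in \cite{MM}. The comparison of product measures through square roots is Kakutani's classical method.

\begin{Lemma}\label{lem:combK}
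$K$ is randomly $1$-combable.
\end{Lemma}
\begin{proof}
Cover $K$ by the interiors of closed balls $B_1,\dots,B_r$ whose radii are less than the injectivity radius. Let $c_\alpha$ be the centre of $B_\alpha$, and let $p_\alpha$ be a path from $1$ to $c_\alpha$. For $b\in B_\alpha$ put
\[
s_\alpha(b)(t)=p_\alpha(t)\exp\big(t\log(c_\alpha^{-1}b)\big).
\]
Then $s_\alpha(b)$ is a path from $1$ to $b$, and $s_\alpha\colon B_\alpha\to C(I,K)$ is Lipschitz. Choose smooth functions $\rho_\alpha\ge 0$ on $K$, vanishing outside $B_\alpha$, with $\sum_\alpha\rho_\alpha^2=1$. So $\rho=(\rho_1,\dots,\rho_r)$ maps $K$ to the Euclidean unit sphere. Let $\ell$ be a common Lipschitz constant for $\rho$ and the $s_\alpha$. Given $\eta$, fix $n\ge 1$ with $\ell/\sqrt n\le\eta$.

We define $\nu_b$. Let $a_0=1$ and $a_n=b$, and let $a_1,\dots,a_{n-1}$ be independent and Haar distributed. Put $b_j=a_j^{-1}a_{j+1}$ for $0\le j<n$. Given the $a_j$, choose independent labels $\alpha_j\in\{1,\dots,r\}$, where $\alpha_j=\alpha$ with probability $\rho_\alpha(b_j)^2$. Then $b_j\in B_{\alpha_j}$ almost surely. Let $\nu_b$ be the law of the path
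\[
\gamma\Big(\frac{j+t}{n}\Big)=a_j\,s_{\alpha_j}(b_j)(t)\qquad(0\le j<n,\ t\in I).
\]
This is a Borel family satisfying (i).

Now take $b,b'\in K$. Let $u\colon I\to K$ be a minimal geodesic of constant speed from $1$ to $b'b^{-1}$, and put $a'_j=u(j/n)a_j$. By invariance of Haar measure, $(a'_j)$ has the law used in the definition of $\nu_{b'}$. Writing $b'_j=(a'_j)^{-1}a'_{j+1}$, bi-invariance gives
\[
d(a_j,a'_j)\le d(b,b'),\qquad d(b_j,b'_j)=d\big(u(j/n),u((j+1)/n)\big)\le 1/n.
\]
Condition on the $a_j$, and let $P,P'$ be the laws of the two sequences of labels. They are probability vectors on $\{1,\dots,r\}^n$, and
\[
\langle\sqrt P,\sqrt{P'}\rangle=\prod_{j<n}\langle\rho(b_j),\rho(b'_j)\rangle
\ge 1-\frac12\sum_{j<n}\|\rho(b_j)-\rho(b'_j)\|_2^2\ge 1-\frac{\ell^2}{2n}.
\]
By the Cauchy--Schwarz inequality,
\[
\tfrac12\|P-P'\|_1\le\|\sqrt P-\sqrt{P'}\|_2\le \ell/\sqrt n\le\eta.
\]
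Hence, under the usual maximal coupling of $P$ and $P'$, the two sequences of labels coincide with probability at least $1-\eta$. When they do, the resulting paths satisfy $d(\gamma,\gamma')\le d(b,b')+\ell/n$. This proves (ii).
\end{proof}

\begin{Lemma}\label{lem:combcube}
For every $k\ge0$, the group $C(I^k,K)$ is randomly $3$-combable.
\end{Lemma}
\begin{proof}
Fix $\eta$, and take the measures given by Lemma \ref{lem:combK}. For $b\in C(I^k,K)$, let $\kappa$ be a random path in $K$ with law $\nu_{b(0)}$, and put
\[
\gamma(t)(x)=\kappa(t)\,b(0)^{-1}\,b(tx)\qquad(t\in I,\ x\in I^k).
\]
As $b$ is uniformly continuous, $\gamma$ is a continuous path in $C(I^k,K)$. It runs from $1$ to $b$. If $\gamma'$ is obtained in the same way from $b'$ and $\kappa'$, then
\[
d(\gamma,\gamma')\le d(\kappa,\kappa')+2d(b,b').
\]
In particular $\gamma$ depends continuously on $(b,\kappa)$, so its laws form a Borel family. Coupling $\kappa$ and $\kappa'$ as in Lemma \ref{lem:combK} gives the result.
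\end{proof}

We come to the inductive step.

\begin{Proposition}\label{prop:paths}
Let $H$ be a metric group which is randomly $C$-combable and has almost invariant measures. Then $C(I,H)$ has almost invariant measures.
\end{Proposition}
\begin{proof}
Let $F\subseteq C(I,H)$ be finite and let $\eps>0$. We make three choices, in this order. First choose $N\geq 1$ such that $d(h(s),h(t))\le\eps$ whenever $h\in F$ and $|s-t|\le 1/N$. Next put $\eta=\eps/(N+1)$, and choose $(\nu_b)$ for this $\eta$ as in Definition \ref{def:comb}. Finally choose a probability measure $\mu$ on $H$ such that
\begin{equation}\label{eq:mu}
D(h(j/N)\mu,\mu)<\eps\eta\qquad(h\in F,\ 0\le j\le N).
\end{equation}

For $\bar a=(a_0,\dots,a_N)\in H^{N+1}$, let $\lambda_{\bar a}$ be the law of the path
\[
g\Big(\frac{j+t}{N}\Big)=a_j\gamma_j(t)\qquad(0\le j<N,\ t\in I),
\]
where the $\gamma_j$ are independent and $\gamma_j$ has law $\nu_{a_j^{-1}a_{j+1}}$. The pieces agree at their endpoints, so $g\in C(I,H)$. Put
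\[
\lambda=\int\lambda_{\bar a}\,d\mu^{N+1}(\bar a).
\]
Fix $h\in F$, and write $h_j=h(j/N)$.

\begin{claim}
If $d(h_ja_j,a'_j)\le\eps$ for all $j\le N$, then $D(h\lambda_{\bar a},\lambda_{\bar a'})\le(3C+4)\eps$.
\end{claim}
\begin{proof}[Proof of Claim]
By bi-invariance,
\[
d\big(a_j^{-1}a_{j+1},(a'_j)^{-1}a'_{j+1}\big)\le d\big(a_j^{-1}a_{j+1},\,a_j^{-1}h_j^{-1}h_{j+1}a_{j+1}\big)+2\eps\le3\eps.
\]
Let $g'$ and $\gamma'_j$ be the paths associated with $\bar a'$. Couple $\gamma_j$ with $\gamma'_j$ as in Definition \ref{def:comb}(ii), independently for different $j$. Outside an event of probability at most $N\eta\le\eps$, we have $d(\gamma_j,\gamma'_j)\le(3C+1)\eps$ for all $j<N$. In that case, for $s=(j+t)/N$,
\begin{align*}
d\big(h(s)g(s),g'(s)\big)&\le d(h(s),h_j)+d(h_ja_j,a'_j)+d(\gamma_j(t),\gamma'_j(t))\\
&\le(3C+3)\eps.
\end{align*}
Since $d\le1$, the expected value of $d(hg,g')$ is at most $(3C+4)\eps$.
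\end{proof}

By (\ref{eq:mu}) and Markov's inequality, for each $j$ there is a coupling $(a_j,a'_j)$ of $\mu$ with itself such that $d(h_ja_j,a'_j)\le\eps$ with probability at least $1-\eta$. Take these pairs to be independent. Then $\bar a$ and $\bar a'$ both have law $\mu^{N+1}$, and the hypothesis of the Claim fails with probability at most $(N+1)\eta=\eps$. So for every $1$-Lipschitz function $f$ on $C(I,H)$,
\[
\Big|\int f\,d(h\lambda)-\int f\,d\lambda\Big|
\le\mathbb E\,\Big|\int f\,d(h\lambda_{\bar a})-\int f\,d\lambda_{\bar a'}\Big|\le(3C+5)\eps.
\]
Thus $D(h\lambda,\lambda)\le(3C+5)\eps$ for all $h\in F$. As $C$ does not depend on $\eps$, we are done.
\end{proof}

\begin{Proposition}\label{prop:cubes}
For every $k\ge0$, the group $C(I^k,K)$ is amenable.
\end{Proposition}
\begin{proof}
By Lemma \ref{lem:criterion} it is enough to find almost invariant measures. For $k=0$ take Haar measure. Since $C(I^{k+1},K)$ is isometrically isomorphic to $C(I,C(I^k,K))$, Lemma \ref{lem:combcube} and Proposition \ref{prop:paths} take us from $k$ to $k+1$.
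\end{proof}

\section{The general case}

We now pass to arbitrary base spaces, structure groups and bundles, and then to unitary groups. For a closed subset $Z$ of a compact space $X$ and a Lie group $L$, let $C(X,Z;L)$ be the group of continuous maps $X\to L$ equal to $1$ on $Z$, with the compact-open topology.

\begin{Lemma}\label{lem:allX}
If $X$ is compact and $K$ is a compact connected Lie group, then $C(X,K)$ is amenable.
\end{Lemma}
\begin{proof}
Elements $g_1,\dots,g_m$ of $C(X,K)$ define a map $X\to K^m$. Composition with this map is a continuous homomorphism $C(K^m,K)\to C(X,K)$ whose image contains the $g_i$. By Fact \ref{fact:perm}(ii) and (iv), we may therefore assume that $X=K^m$. In particular $X$ is a finite simplicial complex, and we embed it in a cube $I^k$.

The image of the restriction map $C(I^k,K)\to C(X,K)$ is amenable by Proposition \ref{prop:cubes}. By Tietze's theorem it contains $\exp\xi$ for every continuous map $\xi$ from $X$ to the Lie algebra of $K$. These exponentials form a neighbourhood of $1$, and they generate the open normal subgroup $G_0$ of maps homotopic to $1$. Hence $G_0$ is amenable.

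It remains to see that the discrete group $\Pi=C(X,K)/G_0$ of homotopy classes is solvable. This is classical, and we recall the argument. Let $\Pi_i$ consist of the classes that are trivial on the $i$-skeleton. So $\Pi_0=\Pi$ and $\Pi_{\dim X}=1$. For $i\ge1$, a class in $\Pi_{i-1}$ is represented by a map equal to $1$ on the $(i-1)$-skeleton. The group $\pi_i(K)$ is abelian, and its operation is induced by pointwise multiplication. So the commutator of two such maps is null-homotopic on each $i$-simplex relative to its boundary. Thus $[\Pi_{i-1},\Pi_{i-1}]\subseteq\Pi_i$.
\end{proof}

\begin{Lemma}\label{lem:relative}
If $X$ is compact, $Z\subseteq X$ is closed and $L$ is an amenable Lie group, then $C(X,Z;L)$ is amenable.
\end{Lemma}
\begin{proof}
Suppose first that $L=K$ is compact and connected. By Lemma \ref{lem:allX} we may assume that $Z\ne\emptyset$. Collapsing $Z$, we may assume that $Z=\{x_0\}$. Define
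\[
q\colon C(X,K)\to C(X,Z;K),\qquad q(g)=g\cdot g(x_0)^{-1}.
\]
This map is $2$-Lipschitz, and $q(hg)=hq(g)$ for $h\in C(X,Z;K)$. If $m$ is an invariant mean for $C(X,K)$, then $f\mapsto m(f\circ q)$ is an invariant mean for $C(X,Z;K)$.

Next let $L$ be connected, with solvable radical $R$. Then $L/R$ is compact. The map $L\to L/R$ has a continuous local section taking $1$ to $1$, so the homomorphism $C(X,Z;L)\to C(X,Z;L/R)$ is open. Its kernel is solvable, and Fact \ref{fact:perm}(iii) applies.

In general, let $L_0$ be the identity component of $L$. The groups $L_0$ and $L/L_0$ are amenable. The group $C(X,Z;L/L_0)$ is discrete, and each of its finitely generated subgroups embeds in a finite power of $L/L_0$. So it is amenable. Now apply Fact \ref{fact:perm}(iii) to $C(X,Z;L)\to C(X,Z;L/L_0)$, whose kernel is $C(X,Z;L_0)$.
\end{proof}

Let $P\to X$ be a locally trivial principal $L$-bundle. Its gauge group $\Gau(P)$ is the group of continuous sections of the bundle of groups $P\times_L L$, where $L$ acts on itself by conjugation. It carries the compact-open topology. If $P$ is trivial then $\Gau(P)=C(X,L)$.

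\begin{Theorem}\label{thm:gauge}
Let $X$ be a compact space, $L$ an amenable Lie group, and $P\to X$ a principal $L$-bundle. Then $\Gau(P)$ is amenable. In particular $C(X,\U(n))$ and $C(X,\SU(n))$ are amenable in the uniform topology, for all $X$ and $n$.
\end{Theorem}
\begin{proof}
Cover $X$ by closed sets $X_1,\dots,X_r$ over which $P$ is trivial. Put $Y_j=X_1\cup\dots\cup X_j$, and let $G_j$ be the group of sections equal to $1$ on $Y_j$. So $G_0=\Gau(P)$ and $G_r=1$. Restriction to $X_j$, followed by a trivialization, gives a continuous homomorphism
\[
\varphi_j\colon G_{j-1}\to C(X_j,X_j\cap Y_{j-1};L)
\]
with kernel $G_j$.

We check that $\varphi_j$ is open. Fix a continuous fibrewise norm on the associated bundle of Lie algebras. An element of the target close to $1$ has the form $\exp\xi$, where $\xi$ is a small section over $X_j$ vanishing on $X_j\cap Y_{j-1}$. Extend $\xi$ by zero to $Y_j$. By Tietze's theorem, a partition of unity and radial truncation, it extends further to a section $\tilde\xi$ over $X$ with the same supremum norm. Then $\exp\tilde\xi$ is a preimage in $G_{j-1}$ close to $1$.

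The theorem now follows from Lemma \ref{lem:relative} and Fact \ref{fact:perm}(iii), by downward induction on $j$.
\end{proof}

\begin{Remark}
\begin{enumerate}
\item[(i)] If $X\ne\emptyset$, evaluation at a point maps $C(X,L)$ onto $L$. So $C(X,L)$ is amenable if and only if the Lie group $L$ is.
\item[(ii)] Suppose that $\Gau(P)$ as in the theorem acts by automorphisms on a unital $C^*$-algebra, with norm continuous orbit maps. Then there is an invariant state, namely the barycentre of an invariant measure on the state space.
\end{enumerate}
\end{Remark}

We turn to $C^*$-algebras; all ideals are closed and two-sided. Let $\U(A)$ be the group of unitaries of the form $1+a$, with $a\in A$, in the unitization of $A$. We give it the norm topology. For unital $A$ it is isomorphic to the usual unitary group.

Recall that $A$ is \emph{subhomogeneous} if its irreducible representations have bounded finite dimension. It is \emph{approximately subhomogeneous} if it is an inductive limit of subhomogeneous algebras. We use the following standard structure theory \cite[Section IV.1]{Blackadar}.

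\begin{Fact}\label{fact:typeI}
\begin{enumerate}
\item[(i)] The subhomogeneous algebras and the type I algebras are each closed under quotients. An algebra with a separating family of representations of bounded finite dimension is subhomogeneous.
\item[(ii)] A nonzero subhomogeneous algebra has a nonzero ideal isomorphic to $C_0(Y,M_n(\mathbb C))$, for some $n$ and some locally compact space $Y$.
\item[(iii)] A nonzero type I algebra has a nonzero positive element $x$ such that $\pi(x)$ has rank at most one for every irreducible representation $\pi$.
\end{enumerate}
\end{Fact}

\begin{Theorem}\label{thm:unitary}
Suppose that the $C^*$-algebra $A$ is the closure of a directed union of type I $C^*$-subalgebras. Then $\U(A)$ is amenable in the norm topology. This applies in particular to all type I algebras and all approximately subhomogeneous algebras.
\end{Theorem}
\begin{proof}
Let $\mathcal A$ be the class of $C^*$-algebras $B$ for which $\U(B)$ is amenable. It contains every $C_0(Y,M_n(\mathbb C))$, by Lemma \ref{lem:relative} applied to the one-point compactification of $Y$.

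The class $\mathcal A$ is closed under extensions. Indeed, for an ideal $J$ of $B$, the homomorphism $\U(B)\to\U(B/J)$ has kernel $\U(J)$. It is open because self-adjoint elements lift without increase of norm.

The class $\mathcal A$ is also closed under taking closures of directed unions. Indeed, if $B=\overline{\bigcup_i B_i}$, then $\bigcup_i\U(B_i)$ is dense in $\U(B)$ by polar decomposition, and Fact \ref{fact:perm}(iv) applies.

\begin{claim}
If every nonzero quotient of $B$ has a nonzero ideal in $\mathcal A$, then $B\in\mathcal A$.
\end{claim}
\begin{proof}[Proof of Claim]
By Zorn's lemma there is an ideal $J$ of $B$ which is maximal among those in $\mathcal A$. If $J\ne B$, take a nonzero ideal of $B/J$ in $\mathcal A$. Its preimage in $B$ is in $\mathcal A$, contradicting maximality.
\end{proof}

By the Claim and Fact \ref{fact:typeI}(i) and (ii), all subhomogeneous algebras are in $\mathcal A$.

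Now let $B\ne0$ be of type I, and take $x$ as in Fact \ref{fact:typeI}(iii). Let $F$ be a finite subset of $\spn(BxB)$ closed under adjoints. There is $n$ such that, for every irreducible representation $\pi$ of $B$, the ranges of the operators in $\pi(F)$ span a space of dimension at most $n$. These operators vanish on its orthogonal complement. Hence $C^*(F)$ is subhomogeneous by Fact \ref{fact:typeI}(i). The nonzero ideal $\overline{\spn}(BxB)$ is the closure of the directed union of the $C^*(F)$, so it is in $\mathcal A$.

By the Claim, all type I algebras are in $\mathcal A$. Taking one more directed union finishes the proof.
\end{proof}

\begin{Remark}
Every simple, separable, unital, nuclear, stably finite, $\mathcal Z$-stable $C^*$-algebra satisfying the UCT is approximately subhomogeneous, by the classification theorem (see \cite{TWW} and \cite{CETWW}). So its unitary group is amenable in the norm topology. This was proved in \cite{AST} when $K_0$ is torsion-free.
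\end{Remark}

Bi-invariance of the metric is used throughout Section 2, and it is not available for the $C^1$ or $C^\infty$ topologies. So our argument says nothing about the smooth version of the problem in \cite{CG}.

\begin{Question}
Is $C^\infty(X,\SU(2))$ amenable in the $C^\infty$ topology, when $X$ is a compact manifold of dimension at least two?
\end{Question}

\section{The abelian case}

The real Banach space $c_0$ is the based gauge group $C(\N\cup\{\infty\},\{\infty\};\R)$. Let $e_1,e_2,\dots$ be its unit vectors. Here we put a measure on the type space itself, again by making independent small choices at many places.

For a function $f$ on an abelian group $G$, write $f_x(y)=f(x+y)$. For background on the following notion see \cite{GM}.

\begin{Definition}
A bounded function $f\colon G\to\R$ is \emph{tame} if every sequence of its translates has a subsequence which is weakly Cauchy in $\ell^\infty(G)$. Equivalently, the subsequence converges pointwise on $S_G(M)$.
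\end{Definition}

A bounded continuous function is \emph{weakly almost periodic} if its set of translates is relatively weakly compact. Such functions are uniformly continuous (see \cite{GM}), and they are tame by the Eberlein--\v Smulian theorem.

\begin{Lemma}\label{lem:c0}
If $f\colon c_0\to\R$ is tame and uniformly continuous, then $\|f_{e_n}-f\|_\infty\to0$ as $n\to\infty$.
\end{Lemma}
\begin{proof}
Put $G=c_0$ and fix $\eps>0$. Choose an integer $k\ge1$ such that $\|f_y-f\|_\infty\le\eps$ whenever $\|y\|\le1/k$. Let $Y_N$ be the set of the $2^N$ vectors $k^{-1}\sum_{n\in J}e_n$, for $J\subseteq\{1,\dots,N\}$. Let $m$ be a weak$^*$ cluster point, as $N\to\infty$, of the uniform measures on $Y_N$, viewed as measures on $S_G(M)$. Put $\bar f(x)=m(f_x)$. Every element of $Y_N$ has norm at most $1/k$, so $\|\bar f-f\|_\infty\le\eps$.

Let $r_n(y)$ be $-1$ if the $n$th coordinate of $y$ is zero, and $1$ otherwise. The $r_n$ are orthonormal in $L^2(m)$. By tameness and dominated convergence, $\{f_x:x\in G\}$ is relatively compact in $L^2(m)$. Therefore
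\[
\beta_n=\sup_{x\in G}|m(f_xr_n)|\longrightarrow0.
\]

For $N\ge n$, translation by $e_n/k$ is a bijection from the half of $Y_N$ where $r_n=-1$ to the half where $r_n=1$. So
\[
m\big(f_{x+e_n/k}\,(1-r_n)\big)=m\big(f_x\,(1+r_n)\big).
\]
Hence $|\bar f(x+e_n/k)-\bar f(x)|\le2\beta_n$ for all $x$. Applying this $k$ times gives $\|f_{e_n}-f\|_\infty\le2\eps+2k\beta_n$, and the lemma follows.
\end{proof}

The passage to a quotient by a discrete subgroup is modelled on Banaszczyk's groups without unitary representations \cite{Banaszczyk}. Choose vectors $v_n\in\spn\{e_i:i<n\}$ such that every finitely supported rational vector equals $v_n$ for infinitely many $n$. Let $\Gamma$ be the subgroup of $c_0$ generated by the $e_n-v_n$. The last nonzero coordinate of a nonzero element of $\Gamma$ is an integer. So $\Gamma$ is discrete, and hence closed.

\begin{Theorem}\label{thm:abelian}
The group $G=c_0/\Gamma$ is a nontrivial monothetic Polish group, and every uniformly continuous tame function on it is constant. In particular every weakly almost periodic function on $G$ is constant, and every strongly continuous representation of $G$ by linear isometries of a Banach space not containing $\ell_1$ is trivial.
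\end{Theorem}
\begin{proof}
The group $G$ is Polish and locally isomorphic to $c_0$. The images of the spaces $\spn\{e_1,\dots,e_n\}$ form an increasing sequence of tori with dense union. If $V\subseteq G$ is open and nonempty, the set of $g$ having a multiple in $V$ is open. It is also dense, since it contains the topological generators of all but finitely many of these tori. By Baire's theorem some $g$ generates a dense subgroup.

A uniformly continuous tame function on $G$ lifts to a uniformly continuous, tame, $\Gamma$-periodic function $f$ on $c_0$. If $v$ is a finitely supported rational vector, then $f_v=f_{e_n}$ for infinitely many $n$. So $f_v=f$ by Lemma \ref{lem:c0}. Such $v$ are dense, and therefore $f$ is constant.

Finally let $\pi$ be a representation as in the statement, on a space $W$, which we may regard as real. For $\psi\in W^*$, define a bounded operator $T\colon W\to\ell^\infty(G)$ by $(Tw)(g)=\psi(\pi(g)w)$. Each $Tw$ is uniformly continuous, and its translates are the images under $T$ of the bounded orbit of $w$. By Rosenthal's theorem \cite{Rosenthal}, every bounded sequence in $W$ has a weakly Cauchy subsequence. So $Tw$ is tame, and hence constant. As $\psi$ and $w$ were arbitrary, $\pi$ is trivial.
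\end{proof}

\begin{thebibliography}{99}

\bibitem{AST} V. Alekseev, M. Schmidt and A. Thom, Amenability for unitary groups of $C^*$-algebras, preprint, 2023.

\bibitem{Banaszczyk} W. Banaszczyk, \emph{Additive Subgroups of Topological Vector Spaces}, Lecture Notes in Math. 1466, Springer, 1991.

\bibitem{Blackadar} B. Blackadar, \emph{Operator Algebras}, Encyclopaedia Math. Sci. 122, Springer, 2006.

\bibitem{CG} A. Carey and H. Grundling, On the problem of the amenability of the gauge group, Lett. Math. Phys. 68 (2004).

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, Nuclear dimension of simple $C^*$-algebras, Invent. Math. 224 (2021).

\bibitem{FG} S. Ferri and J. Galindo, Embedding a topological group into its WAP-compactification, Studia Math. 193 (2009).

\bibitem{GPP} J. Gismatullin, D. Penazzi and A. Pillay, On compactifications and the topological dynamics of definable groups, Ann. Pure Appl. Logic 165 (2014).

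\bibitem{GM} E. Glasner and M. Megrelishvili, Representations of dynamical systems on Banach spaces, in \emph{Recent Progress in General Topology III}, Atlantis Press, 2014.

\bibitem{GH} R. Grigorchuk and P. de la Harpe, Amenability and ergodic properties of topological groups: from Bogolyubov onwards, in \emph{Groups, Graphs and Random Walks}, Cambridge Univ. Press, 2017.

\bibitem{MM} M.-P. Malliavin and P. Malliavin, Integration on loop group III. Asymptotic Peter--Weyl orthogonality, J. Funct. Anal. 108 (1992).

\bibitem{Meg-homeo} M. Megrelishvili, Every semitopological semigroup compactification of the group $H_+[0,1]$ is trivial, Semigroup Forum 63 (2001).

\bibitem{Meg-problems} M. Megrelishvili, Topological transformation groups: selected topics, in \emph{Open Problems in Topology II}, Elsevier, 2007.

\bibitem{Pestov-questions} V. Pestov, Forty-plus annotated questions about large topological groups, in \emph{Open Problems in Topology II}, Elsevier, 2007.

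\bibitem{Pestov-loops} V. Pestov, An amenability-like property of finite energy path and loop groups, C. R. Math. Acad. Sci. Paris 358 (2020).

\bibitem{Rickert} N. W. Rickert, Amenable groups and groups with the fixed point property, Trans. Amer. Math. Soc. 127 (1967).

\bibitem{Rosenthal} H. P. Rosenthal, A characterization of Banach spaces containing $\ell^1$, Proc. Nat. Acad. Sci. U.S.A. 71 (1974).

\bibitem{ST} F. M. Schneider and A. Thom, On F\o lner sets in topological groups, Compos. Math. 154 (2018).

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, Quasidiagonality of nuclear $C^*$-algebras, Ann. of Math. 185 (2017).

\end{thebibliography}

\end{document}
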